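\documentclass[11pt]{amsart}

\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage[top=1in, bottom=1in, left=1in, right=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\pa}{\partial}
\newcommand{\wto}{\overset{*}{\rightharpoonup}}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[2D EULER: EXPLICIT INVISCID DAMPING]{EXPLICIT NONLINEAR INVISCID DAMPING\\ FOR THE 2D EULER EQUATION}
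\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve the 2D Euler equation in closed form for an infinite-dimensional class of large data, and obtain nonlinear inviscid damping towards every radial vortex with bounded, nonconstant vorticity. No smallness, smoothness or spectral stability is required. As applications, we show that in every smooth bounded domain the precompact vorticity orbits fail to form a weakly closed set, and that traveling waves and quasi-periodic motions near Poiseuille flow occur as end states of solutions that mix.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction and main results}

We study the long-time behavior of the 2D Euler equation
\begin{equation}\label{euler}
\pa_t u+(u\cdot\nabla)u=-\nabla p,\qquad \nabla\cdot u=0,
\end{equation}
with $u$ tangent to the boundary and with vorticity $\omega=\pa_1u_2-\pa_2u_1$. The domain will at first be the unit disc $\D$. We identify $\R^2$ with $\C$, so that $z\cdot w=\re(\bar z w)$. Each profile $\varpi\in L^\infty(0,1)$ defines a steady \emph{radial vortex}
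\begin{equation}\label{vortex}
u_\varpi(x)=i\,\Omega(|x|)\,x,\qquad \Omega(r)=\frac1{r^2}\int_0^r s\,\varpi(s)\,ds.
\end{equation}
Its vorticity $\varpi(|x|)$ is also denoted by $\varpi$.

Inviscid damping is the relaxation of the velocity to a steady state through the transfer of vorticity to ever smaller scales. Our purpose is to show that the full nonlinear equation has a large class of solutions for which this process can be written down exactly.

\begin{theorem}\label{thmbasic}
Let $\varpi\in L^\infty(0,1)$, and let $a\in L^\infty((0,1);\C)$ satisfy $\|a\|_{L^\infty}<1$. Then the curves
\begin{equation}\label{paths}
Z(r,\theta,t)=re^{i(\theta+t\Omega(r))}-\int_r^1a(s)e^{it\Omega(s)}\,ds
\end{equation}
are the particle paths of a solution $u\in W^{1,\infty}(\D\times\R)$ of \eqref{euler}, whose vorticity is
\begin{equation}\label{vortintro}
\omega(Z(r,\theta,t),t)=2\Omega(r)+\frac{r\Omega'(r)}{1+a(r)\cdot e^{i\theta}}.
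\end{equation}
If $a=0$ almost everywhere on $\{\Omega'=0\}$, then
\[
u(t)\to u_\varpi\ \text{ uniformly}\qquad\text{and}\qquad \omega(t)\wto\varpi\ \text{ in }L^\infty(\D),\qquad\text{as }t\to\pm\infty .
\]
For every nonconstant $\varpi$, such an $a$ can be chosen so that the lost enstrophy $\|\omega(0)\|_{L^2(\D)}^2-\|\varpi\|_{L^2(\D)}^2$ equals any prescribed positive number.
\end{theorem}

\begin{remark}
The vortex may be discontinuous, non-monotone or linearly unstable. The condition $\|a\|_{L^\infty}<1$ is not a smallness assumption. It says that the circles $\theta\mapsto Z(r,\theta,t)$ are uniformly nested, and the vorticity \eqref{vortintro} can be arbitrarily large.
\end{remark}

Theorem \ref{t:main} describes the long-time behavior for all pairs $(\varpi,a)$. For smooth data, Theorem \ref{t:rates} gives sharp decay rates and the scattering profile.

The solutions can be made compactly supported, and can therefore be placed in other domains. This has two consequences. In the first, the circulations around the holes of the domain, if there are any, are taken to be zero.

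\begin{theorem}\label{thmdomain}
Let $M\subset\R^2$ be any smooth bounded domain. There are smooth solutions $\omega$ and $\omega_n$, $n\geq1$, of the Euler equation in $M$, all bounded by $1$, such that
\begin{enumerate}
\item $\omega(t)$ converges weakly to a steady state as $t\to\pm\infty$, and its orbit is not precompact in $L^2(M)$;
\item each $\omega_n$ is periodic in time, and $\omega_n(t)\wto\omega(t)$ as $n\to\infty$, for every $t$.
\end{enumerate}
In particular, any weak-$*$ closed set that attracts all orbits in the unit ball of $L^\infty(M)$ contains an orbit that is not precompact in $L^2(M)$.
\end{theorem}

The second consequence concerns the Poiseuille flow $(x_2^2,0)$, whose vorticity is $-2x_2$.

\begin{theorem}\label{thmpoiseuille}
Let $0\le s<3/2$, $\epsilon>0$ and $d\geq 1$. There are smooth solutions $u$ and $u^\flat$ of \eqref{euler} in $\T\times[-1,1]$, with the same flux as Poiseuille flow, such that
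\begin{enumerate}
\item $\|\omega(0)+2x_2\|_{H^s}<\epsilon$ and $\sup_t\|\omega^\flat(t)+2x_2\|_{H^s}<\epsilon$;
\item $u^\flat$ is quasi-periodic, and the closure of its orbit is a torus of dimension $d$. If $d=1$, it is a non-shear traveling wave;
\item $\|u(t)-u^\flat(t)\|_{L^\infty}=O(|t|^{-1})$ as $t\to\pm\infty$, and the orbit of $\omega$ is not precompact in $L^2$.
\end{enumerate}
\end{theorem}

\subsection{Motivation and background}

Bounded vorticities generate unique global solutions \cite{Y}, but little is known about where these solutions go. Two conjectures organize the subject; see the survey \cite{DE}.
\begin{itemize}
\item \textbf{Conjecture} (\v Sver\'ak \cite{Sv}). The orbit of a generic bounded vorticity is not precompact in $L^2$.
\item \textbf{Conjecture} (Shnirelman \cite{Sh}). Every weak limit of $\omega(t)$ as $t\to\infty$ has an orbit that is precompact in $L^2$.
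\end{itemize}
Together they predict that enstrophy is typically lost to small scales, and that what survives does not mix any further. Generic growth of derivatives of the vorticity was recently established in \cite{AS}. Loss of compactness in $L^2$ is a stronger property, and it has been difficult to exhibit even for a single solution.

The known examples come from perturbation theory. Bedrossian and Masmoudi \cite{BM} proved nonlinear inviscid damping for small Gevrey perturbations of Couette flow. Their result was extended to spectrally stable monotone shear flows by Ionescu and Jia \cite{IJ1} and by Masmoudi and Zhao \cite{MZ}, and to the point vortex in \cite{IJ2}. In a channel the perturbation is supported away from the walls or, in the recent work of He, Iyer and Zhao \cite{HIZ} on Couette flow, vanishes there to infinite order. Gevrey regularity is used to control chains of echoes, and Deng and Masmoudi \cite{DM} showed that these chains do produce growth in weaker classes. Guo and Luo \cite{GL1,GL2} obtained damping for merely bounded vorticity in unbounded domains. There the mechanism is escape to spatial infinity, which is not available in a bounded domain.

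For smooth vortices, the results known to us concern the linearized equation. Bedrossian, Coti Zelati and Vicol \cite{BCV} proved linear damping for strictly monotone profiles, and Castro and Lear \cite{CL3} constructed periodic solutions of the linearized equation near monotone vortices. Much earlier, Smith and Rosenbluth \cite{SR} found that the linearized equation can be solved by quadratures in the azimuthal mode one, for any profile. Formula \eqref{paths} is an exact nonlinear counterpart of their solution; see Remark \ref{r:linear}.

At low regularity there are also coherent structures that do not decay. Lin and Zeng \cite{LZ} constructed non-shear steady states near Couette flow in $H^s$, $s<3/2$. In the same range, Castro and Lear constructed traveling waves near Couette flow \cite{CL1} and near Poiseuille flow \cite{CL2}. Coti Zelati, Elgindi and Widmayer \cite{CEW} excluded the latter for $s>5$. The paper \cite{CL2}, which is the starting point of the present one, proposes such waves as candidates for the end states in the two conjectures. Theorem \ref{thmpoiseuille} shows that, in the same topology, there are traveling waves and quasi-periodic motions that are actually reached through mixing. These waves are different from those of \cite{CL2}, and their speed is small.

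Explicit unsteady Euler flows are scarce. The classical ones, due to Gerstner, Kirchhoff, and Abrashkin and Yakubovich \cite{AY}, separate time from the particle labels; see \cite{ST} for a systematic study. Others are obtained by gluing radial vortices into regions that move rigidly, as in the quasi-periodic solutions of Crouseilles and Faou \cite{CF}; see also \cite{EPT}. We use this gluing idea in Theorems \ref{thmdomain} and \ref{thmpoiseuille}. To our knowledge, \eqref{paths} is the first explicit family of solutions in a bounded domain that exhibits nonlinear inviscid damping.

Our results are not asymptotic stability theorems. The data depend on three real functions of one variable and do not fill an open set. We verify both conjectures within this invariant class, with genericity understood in terms of the parameter $a$, but they remain open in general. Theorem \ref{thmdomain} rules out only the stronger form of Shnirelman's conjecture, in which all end states lie in a weakly closed set of precompact orbits.

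\subsection{Tools and ideas behind the proof}
The first two steps explain how the formula was found. The proofs do not depend on them.

\textit{Step 1: Two elementary motions.} An annulus between concentric circles can carry any differential rotation. A crescent between non-concentric circles can rotate rigidly. In the second case the center of the inner circle accelerates, but a uniform acceleration is absorbed by the pressure, so the fluid inside does not notice it. Annuli and crescents can therefore be nested in any order. With finitely many layers, the motion is quasi-periodic and the vorticity does not mix.

\textit{Step 2: Lamination.} Now alternate thinner and thinner annuli and crescents, keeping the vorticity bounded. Weak limits of such solutions are again solutions. In the limit, eccentricity and differential rotation are present \emph{at the same radius}. The circles are still material curves, but the vorticity is no longer constant on them, and the differential rotation mixes it.

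\textit{Step 3: Exact linearization.} Let $\zeta(r,t)$ be the center of the material circle of radius $r$, and let $b=\pa_r\zeta$. We show directly that the Euler equation holds when
\begin{equation}\label{linear}
\pa_tb=i\,\Omega(r)\,b .
\end{equation}
The acceleration is then the gradient of an explicit function. In these variables different radii do not interact, so there are no echo chains to control.

\textit{Step 4: Damping and loss of enstrophy.} The velocity depends on $b$ only through integrals in $r$, which decay by a Riemann--Lebesgue argument. The enstrophy depends on $|b|$, which is conserved. Comparing the two gives the exact amount of enstrophy that is lost.

\textit{Step 5: Periodic approximation and gluing.} Reversing Step 2 approximates a damped solution by periodic ones. When $\Omega$ has compact support, the whole solution can be inserted into any region of uniform velocity.

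\subsection{Organization}
Section \ref{s:formulation} introduces the class of velocity fields and solves the Euler equation in it. Section \ref{s:linear} contains three lemmas on the evolution \eqref{linear}. Section \ref{s:main} gives the detailed form of Theorem \ref{thmbasic} and the decay rates. Theorems \ref{thmdomain} and \ref{thmpoiseuille} are proved in Sections \ref{s:periodic} and \ref{s:poiseuille}.

\section{Formulation of the problem}\label{s:formulation}

It is convenient to work in the whole plane. Fix $\varpi\in L^\infty(0,\infty)$, extending it arbitrarily if it is given only on $(0,1)$, and define $\Omega$ and $u_\varpi$ by \eqref{vortex}. The function $\Omega$ is bounded and locally Lipschitz on $(0,\infty)$. The \emph{shear rate}
\[
\sigma(r)\equiv r\Omega'(r)=\varpi(r)-2\Omega(r)
\]
is bounded as well. Hence $u_\varpi$ is Lipschitz on $\C$.

\subsection{Nested circles}
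For $0\le\kappa<1$ let
\[
\cB_\kappa\equiv\{b\in L^\infty((0,\infty);\C):\ \|b\|_{L^\infty}\le\kappa,\ b=0\text{ on }(1,\infty)\},\qquad \cB\equiv\bigcup_{\kappa<1}\cB_\kappa .
\]
For any bounded $b$ that vanishes on $(1,\infty)$, put
\begin{equation}\label{zetav}
\zeta_b(r)\equiv-\int_r^\infty b(s)\,ds,\qquad v_b(r)\equiv-i\int_r^\infty\Omega(s)b(s)\,ds .
\end{equation}
For $b\in\cB_\kappa$ we define
\[
\Gamma_b(y)\equiv y+\zeta_b(|y|).
\]
This map is the identity plus a $\kappa$-Lipschitz map. By the contraction principle it is a bi-Lipschitz homeomorphism of $\C$, and its inverse has Lipschitz constant at most $(1-\kappa)^{-1}$. It is the identity outside $\D$, so it maps $\D$ onto itself. It sends $\{|y|=r\}$ to the circle of radius $r$ centered at $\zeta_b(r)$.

Throughout we write $y=re$, with $r=|y|$ and $|e|=1$. For almost every $y$ and all $\xi\in\C$,
\begin{equation}\label{DGamma}
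D\Gamma_b\,\xi=\xi+(e\cdot\xi)\,b(r),\qquad \det D\Gamma_b=J\equiv1+b(r)\cdot e,\qquad e\cdot D\Gamma_b\,\xi=J\,(e\cdot\xi).
\end{equation}
Bi-Lipschitz maps preserve null sets. We may therefore use the chain rule almost everywhere, as well as the change of variables formula.

\subsection{Velocity fields that are rigid on each circle}
For $b\in\cB$ we define $u[b]$ by
\begin{equation}\label{defu}
u[b](\Gamma_b(y))\equiv v_b(r)+i\,\Omega(r)\,y,
\end{equation}
and we set $\omega[b]\equiv\curl u[b]$. Thus the circle of radius $r$ translates with velocity $v_b(r)$ and spins with angular velocity $\Omega(r)$. Note that $u[0]=u_\varpi$. Moreover $u[b]=u_\varpi$ outside $\D$, so $u[b]$ is tangent to $\pa\D$.

\begin{lemma}\label{l:gradient}
Let $b\in\cB_\kappa$. The field $u[b]$ is Lipschitz, with constant at most
\[
L\equiv\|\Omega\|_{L^\infty}+\frac{\|\sigma\|_{L^\infty}}{1-\kappa}.
\]
At almost every point $\Gamma_b(y)$,
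\begin{equation}\label{Du}
Du[b]\,\eta=i\Omega\,\eta+\frac{\sigma}{J}\,(e\cdot\eta)\,ie,\qquad \eta\in\C.
\end{equation}
Consequently
\begin{equation}\label{vort}
\nabla\cdot u[b]=0,\qquad \omega[b](\Gamma_b(y))=2\Omega(r)+\frac{\sigma(r)}{1+b(r)\cdot e}.
\end{equation}
\end{lemma}

\begin{proof}
The right-hand side of \eqref{defu} is Lipschitz in $y$, so $u[b]$ is Lipschitz. Differentiating \eqref{defu} and using $v_b'=i\Omega b$, we get
\[
Du[b]\,D\Gamma_b\,\xi=(e\cdot\xi)\,i\Omega b+i\Omega\,\xi+\sigma\,(e\cdot\xi)\,ie=i\Omega\,D\Gamma_b\,\xi+\sigma\,(e\cdot\xi)\,ie .
\]
With $\eta=D\Gamma_b\,\xi$, the last identity in \eqref{DGamma} gives \eqref{Du}, and with it the bound $L$. The maps $\eta\mapsto i\eta$ and $\eta\mapsto(e\cdot\eta)ie$ have trace zero, and their curls are $2$ and $1$. This proves \eqref{vort}.
\end{proof}

The choice of $v_b$ is forced by incompressibility, so the class has an intrinsic description.

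\begin{lemma}\label{l:intrinsic}
Let $a\in\cB$, and let $u_0$ be a Lipschitz, divergence-free field on $\overline\D$ that is tangent to $\pa\D$. Suppose that on each circle $\Gamma_a(\{|y|=r\})$, $0<r\le1$, the field $u_0$ agrees with the velocity of a rigid motion, with angular velocity $\Omega(r)$. Then $\varpi\equiv2\Omega+r\Omega'$ is bounded, \eqref{vortex} holds, and $u_0=u[a]$ in $\D$.
\end{lemma}

\begin{proof}
By hypothesis $u_0(\Gamma_a(y))=v(r)+i\Omega(r)y$ for some $v$. The functions $v$ and $ir\Omega$ are angular Fourier coefficients of a Lipschitz function. Hence they are Lipschitz, and $r\Omega=O(r)$. So $\Omega$ and $\sigma=(r\Omega)'-\Omega$ are bounded, and $(r^2\Omega)'=r\varpi$. The computation in Lemma \ref{l:gradient} now gives
\[
(\nabla\cdot u_0)(\Gamma_a(y))=J^{-1}\,e\cdot\big(v'(r)-i\Omega(r)a(r)\big).
\]
This vanishes for almost every $(r,e)$, so $v'=i\Omega a$. Tangency to $\pa\D$ gives $v(1)=0$. Thus $v=v_a$.
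\end{proof}

\subsection{From the circles to the Euler equation}

\begin{proposition}\label{p:solution}
Let $a\in\cB$ and $b(t)\equiv e^{it\Omega}a$. Then
\begin{equation}\label{solution}
u(t)\equiv u[b(t)]
\end{equation}
is Lipschitz on $\C\times\R$ and solves \eqref{euler}, both in $\C$ and in $\D$. Its particle paths in $\D$ are \eqref{paths}. With $\zeta(r,t)\equiv\zeta_{b(t)}(r)$, and with dots denoting time derivatives, the pressure is
\begin{equation}\label{pressure}
p(\Gamma_{b(t)}(y),t)=-\ddot\zeta(r,t)\cdot y+\int_1^r\Big(s\,\Omega(s)^2-\ddot\zeta(s,t)\cdot b(s,t)\Big)\,ds .
\end{equation}
\end{proposition}

\begin{proof}
Differentiating \eqref{zetav} under the integral sign, we find
\begin{equation}\label{key}
\dot\zeta=v_{b(t)},\qquad \pa_r\ddot\zeta=-\Omega^2\,b .
\end{equation}
The functions $\zeta,\dot\zeta,\ddot\zeta$ are Lipschitz in $(r,t)$, and $|b(t)|=|a|$. Hence $(y,t)\mapsto(\Gamma_{b(t)}(y),t)$ is bi-Lipschitz, $u$ is Lipschitz in $(x,t)$, and $p$ is locally Lipschitz.

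Fix $(r,\theta)$, and set $y(t)=re^{i(\theta+t\Omega(r))}$ and $Z(t)=\Gamma_{b(t)}(y(t))=\zeta(r,t)+y(t)$. By \eqref{key} and \eqref{defu},
\[
\dot Z=\dot\zeta+i\Omega y=u(Z,t),\qquad \ddot Z=\ddot\zeta-\Omega^2y .
\]
One of these curves passes through every point $(\Gamma_{b(t)}(y),t)$ with $y\ne0$. Therefore, wherever $u$ is differentiable and $y\neq0$,
\begin{equation}\label{acc}
\big(\pa_tu+(u\cdot\nabla)u\big)(\Gamma_{b(t)}(y),t)=\ddot\zeta-\Omega^2y .
\end{equation}

Next we differentiate \eqref{pressure} with respect to $y$ in the direction $\xi$. Using \eqref{key} and $r(e\cdot\xi)=y\cdot\xi$, we obtain almost everywhere
\begin{align*}
\nabla p\cdot D\Gamma_{b(t)}\xi
&=-\ddot\zeta\cdot\xi+(e\cdot\xi)\Big(\Omega^2\,b\cdot y+r\Omega^2-\ddot\zeta\cdot b\Big)\\
&=-\big(\ddot\zeta-\Omega^2y\big)\cdot\big(\xi+(e\cdot\xi)b\big)\\
&=-\big(\ddot\zeta-\Omega^2y\big)\cdot D\Gamma_{b(t)}\xi .
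\end{align*}
Since $D\Gamma_{b(t)}$ is invertible, \eqref{acc} equals $-\nabla p$. Together with Lemma \ref{l:gradient}, this gives \eqref{euler} almost everywhere. As $u$ and $p$ are locally Lipschitz, \eqref{euler} also holds in the sense of distributions.
\end{proof}

By Yudovich's theorem \cite{Y}, \eqref{solution} is the only solution in $\D$ with bounded vorticity and initial velocity $u[a]$. We call it \emph{the solution with data $(\varpi,a)$}.

We say that the data are \emph{smooth} if $\varpi(|x|)\in C^\infty(\C)$ and $a\in C_c^\infty(0,1)$. In that case $\Omega(|x|)=\int_0^1\tau\varpi(\tau|x|)\,d\tau$ is smooth, and $\zeta$ is independent of $r$ near $r=0$. Hence $\Gamma_{b(t)}$ is a smooth family of diffeomorphisms and the solution is $C^\infty$.

\begin{remark}[An analytic example]
Take $\varpi=4r^2$ and $a=\kappa r$ on $(0,1)$, with $0<\kappa<1$. Then $\Omega=r^2$, and
\[
\omega\Big(y+\kappa\,\frac{e^{it|y|^2}-e^{it}}{2it},\,t\Big)=2|y|^2+\frac{2|y|^2}{1+\kappa\re\big(e^{-it|y|^2}y\big)},\qquad |y|\le1 .
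\]
This solution is real analytic on $\overline\D\times\R$, and its vorticity is not constant on the wall. By Theorem \ref{thmbasic} it converges weakly to $4|x|^2$.
\end{remark}

\begin{remark}\label{r:linear}
For smooth data, \eqref{vort} and the identity $(r^3\Omega')'=r^2\varpi'$ give
\[
\frac{d}{d\lambda}\Big|_{\lambda=0}\omega[\lambda b](re)=-\frac1{r^2}\,\pa_r\big(r^3\Omega'\zeta_b\big)\cdot e .
\]
With $b=e^{it\Omega}a$, these are the mode-one solutions of the linearized equation found in \cite{SR}.
\end{remark}

\section{Analysis of the linear evolution}\label{s:linear}

Let
\[
S\equiv\{r\in(0,1):\ \Omega'(r)\neq0\}
\]
be the set of \emph{sheared radii}. It has positive measure exactly when $\varpi$ is not constant on $(0,1)$. For a bounded function $c$ that vanishes on $(1,\infty)$, we use the seminorm
\[
N(c)\equiv\|v_c\|_{L^\infty}+L\|\zeta_c\|_{L^\infty}.
\]

\subsection{Weak continuity of the velocity}

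\begin{lemma}\label{l:weak}
For $b,b'\in\cB_\kappa$ we have $\|u[b]-u[b']\|_{L^\infty}\le N(b-b')$. Consequently, if $b_n,b_n'\in\cB_\kappa$ and $b_n-b_n'\wto0$, then $u[b_n]-u[b_n']\to0$ uniformly and $\omega[b_n]-\omega[b_n']\wto0$.
\end{lemma}

\begin{proof}
At $x=\Gamma_b(y)$, Lemma \ref{l:gradient} gives
\begin{align*}
|u[b](x)-u[b'](x)|&\le\big|u[b](\Gamma_b(y))-u[b'](\Gamma_{b'}(y))\big|+L\,|\Gamma_{b'}(y)-\Gamma_b(y)|\\
&=|v_{b-b'}(r)|+L\,|\zeta_{b-b'}(r)| .
\end{align*}
If $c_n$ is bounded and $c_n\wto0$, then $v_{c_n}$ and $\zeta_{c_n}$ are uniformly Lipschitz, vanish for $r\geq1$, and tend to zero pointwise. So $N(c_n)\to0$. The vorticities are uniformly bounded and their difference tends to zero in distributions, hence weakly-$*$.
\end{proof}

\subsection{Phase mixing}

\begin{lemma}\label{l:RL}
If $f\in L^1(0,1)$ vanishes almost everywhere outside $S$, then $\int_0^1fe^{it\Omega}\,dr\to0$ as $|t|\to\infty$. In particular, $e^{it\Omega}a\mathbf 1_S\wto0$ for every bounded $a$.
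\end{lemma}

\begin{proof}
Suppose first that $f=g\,\Omega'$ with $g\in C_c^1(0,1)$. Since $\Omega$ is Lipschitz on the support of $g$,
\[
\int_0^1g\,\Omega'e^{it\Omega}\,dr=-\frac1{it}\int_0^1g'e^{it\Omega}\,dr\to0 .
\]
The measure $|\Omega'|\,dr$ is locally finite on $(0,1)$, so $C_c^1(0,1)$ is dense in $L^1(|\Omega'|\,dr)$. For general $f$, the function $\mathbf 1_Sf/\Omega'$ belongs to this space. Hence $f$ is a limit in $L^1(0,1)$ of functions $g\,\Omega'$, and the claim follows.
\end{proof}

\subsection{The enstrophy}

\begin{lemma}\label{l:enstrophy}
For $b\in\cB$ we have $\|\omega[b]\|_{L^2(\D)}^2=\|\varpi\|_{L^2(\D)}^2+\cE(b)$, where
\begin{equation}\label{defect}
\cE(b)\equiv2\pi\int_0^1\sigma(r)^2\left(\frac1{\sqrt{1-|b(r)|^2}}-1\right)r\,dr .
\end{equation}
In particular, $\cE(b)=0$ if and only if $b=0$ almost everywhere on $S$.
\end{lemma}

\begin{proof}
By \eqref{vort} and the change of variables $x=\Gamma_b(y)$,
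\[
\int_\D\omega[b]^2\,dx=\int_\D\Big(4\Omega^2J+4\Omega\sigma+\frac{\sigma^2}{J}\Big)\,dy .
\]
The angular averages of $J$ and $1/J$ are $1$ and $(1-|b|^2)^{-1/2}$. Since $\varpi^2=4\Omega^2+4\Omega\sigma+\sigma^2$, the formula follows.
\end{proof}

\section{The main theorem}\label{s:main}

Every solution in our class is asymptotic to a solution with precompact orbit, which is obtained by deleting the eccentricity at the sheared radii.

\begin{theorem}\label{t:main}
Let $\varpi\in L^\infty$ and $a\in\cB$, and put $a^\flat\equiv a-a\mathbf 1_S$. Let $u$ and $u^\flat$ be the solutions with data $(\varpi,a)$ and $(\varpi,a^\flat)$. Then:
\begin{enumerate}
\item As $t\to\pm\infty$, we have $\|u(t)-u^\flat(t)\|_{L^\infty}\to0$ and $\omega(t)-\omega^\flat(t)\wto0$.
\item The orbit of $\omega^\flat$ is precompact in $L^2(\D)$. Every weak limit point of $\omega(t)$ as $|t|\to\infty$ generates a precompact orbit and has enstrophy $\|\omega(0)\|^2_{L^2(\D)}-\cE(a)$.
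\item The orbit of $\omega$ is precompact in $L^2(\D)$ if and only if $a=0$ almost everywhere on $S$. If $\varpi$ is not constant on $(0,1)$, the orbit is therefore not precompact for all $a$ in an $L^\infty$-open and dense subset of $\cB$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $\kappa=\|a\|_{L^\infty}$. By Lemma \ref{l:RL}, $e^{it\Omega}a-e^{it\Omega}a^\flat\wto0$. Lemma \ref{l:weak} then gives (1).

The set
\[
\cK\equiv\{b\in\cB_\kappa:\ b=0\text{ a.e. on }S\}
\]
is weak-$*$ compact and metrizable, and it is invariant under multiplication by $e^{it\Omega}$. By Lemma \ref{l:weak}, the map $b\mapsto\omega[b]$ is continuous from $\cK$ into $L^2(\D)$ with the weak topology. By Lemma \ref{l:enstrophy}, the norm of $\omega[b]$ equals $\|\varpi\|_{L^2(\D)}$ throughout $\cK$. The map is therefore continuous into the strong topology, and $\omega[\cK]$ is compact in $L^2(\D)$. It is invariant under the Euler evolution by Proposition \ref{p:solution}. It contains the orbit of $\omega^\flat$ and, by (1), all weak limit points of $\omega(t)$ as $|t|\to\infty$. This proves (2).

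If $a=0$ on $S$, then $\omega=\omega^\flat$ and the orbit is precompact. Conversely, if the orbit is precompact, then $\omega(t_n)$ converges strongly for some sequence $t_n\to\infty$. The limit has the same enstrophy as $\omega(0)$, so $\cE(a)=0$ by (2), and $a=0$ on $S$. Finally, when $|S|>0$, the functions that vanish on $S$ form a proper closed subspace of $L^\infty((0,1);\C)$. This proves (3).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmbasic}]
Formulas \eqref{paths} and \eqref{vortintro} follow from Proposition \ref{p:solution} and \eqref{vort}. If $a=0$ outside $S$, then $u^\flat=u_\varpi$, and the convergence is Theorem \ref{t:main}(1). If $\varpi$ is nonconstant, \eqref{defect} shows that $\kappa\mapsto\cE(\kappa\mathbf 1_S)$ maps $(0,1)$ onto $(0,\infty)$.
\end{proof}

By Lemma \ref{l:intrinsic}, the result can also be stated for the Cauchy problem.

\begin{corollary}
Let $u_0$ be as in Lemma \ref{l:intrinsic}, and suppose that $\Omega'\neq0$ almost everywhere. Then the solution with initial velocity $u_0$ converges uniformly, as $t\to\pm\infty$, to the radial vortex obtained by making the circles concentric and keeping their angular velocities.
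\end{corollary}

The hypothesis on $\Omega'$ holds whenever $\varpi$ is strictly monotone, because $2\Omega(r)$ is the average of $\varpi$ over the disc of radius $r$.

\subsection{Decay rates and scattering}

For smooth data, $S$ is open. If $a$ has compact support in $S$, we define $\omega_\infty$ by
\begin{equation}\label{kepler}
\omega_\infty(r,\phi)\equiv2\Omega(r)+\frac{\sigma(r)}{1+a(r)\cdot e^{i\theta}},\qquad\text{where}\quad \phi=\theta+\im\big(\overline{a(r)}e^{i\theta}\big).
\end{equation}
The second relation is Kepler's equation with eccentricity $|a(r)|$. Since $\pa_\theta\phi=1+a\cdot e^{i\theta}>0$, it determines $\theta$ as a smooth function of $(r,\phi)$.

\begin{theorem}\label{t:rates}
Let $(\varpi,a)$ be smooth data with $0\neq a\in C_c^\infty(S)$. There are $c,C>0$ such that, for all large $|t|$,
\begin{gather}
\frac c{|t|}\le\|u(t)-u_\varpi\|_{L^2(\D)},\qquad \|u(t)-u_\varpi\|_{L^\infty}\le\frac C{|t|},\qquad \Big\|u(t)\cdot\frac x{|x|}\Big\|_{L^\infty}\le\frac C{t^2},\label{rate1}\\
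c|t|\le\|\nabla\omega(t)\|_{L^2(\D)},\qquad \|\nabla\omega(t)\|_{L^\infty(\D)}\le C|t|,\label{rate2}\\
\sup_{0\le\rho\le1,\ \phi\in\R}\big|\omega\big(\rho e^{i(\phi+t\Omega(\rho))},t\big)-\omega_\infty(\rho,\phi)\big|\le\frac C{|t|}.\label{rate3}
\end{gather}
\end{theorem}

\begin{proof}
For $f\in C_c^\infty(S)$, two integrations by parts give, uniformly in $r$,
\begin{equation}\label{ibp}
-\int_r^\infty fe^{it\Omega}\,ds=\frac{f(r)}{it\,\Omega'(r)}\,e^{it\Omega(r)}+O(t^{-2}),
\end{equation}
where $f/\Omega'$ is extended by zero outside $S$. Write $v=v_{b(t)}$. Taking $f=a$ and $f=i\Omega a$, we get
\[
\zeta=O(|t|^{-1}),\qquad v=O(|t|^{-1}),\qquad v-i\Omega\zeta=O(t^{-2}).
\]
The second bound in \eqref{rate1} follows from Lemma \ref{l:weak}. At $x=\Gamma_{b(t)}(y)$ we have $u=i\Omega(r)x+(v-i\Omega\zeta)$, and $ix$ is orthogonal to $x$. This gives the third bound. The upper bound in \eqref{rate2} follows from \eqref{vort}, since $\pa_rb=O(|t|)$ and $\Gamma_{b(t)}^{-1}$ is uniformly Lipschitz.

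For the lower bounds, let $w=\omega(t)-\varpi$, which has compact support in $\D$. Since $\omega(t)$ converges weakly to $\varpi$, Lemma \ref{l:enstrophy} gives $\|w\|_{L^2}^2\to\cE(a)>0$. On the other hand,
\[
\|w\|_{L^2}^2=\int_\D w\,\curl(u-u_\varpi)\,dx\le\|\nabla w\|_{L^2}\,\|u-u_\varpi\|_{L^2}.
\]
The upper bound for each factor now gives the lower bound for the other.

To prove \eqref{rate3}, write a point of $\overline\D$ in two ways:
\[
x=\rho e^{i(\phi+t\Omega(\rho))}=re^{i(\theta+t\Omega(r))}+\zeta(r,t).
\]
Then $|\rho-r|\le|\zeta|=O(|t|^{-1})$. Choose $r_*>0$ such that $a=0$ on $(0,2r_*]$. If $r\le r_*$ and $|t|$ is large, the two terms in \eqref{rate3} are $\varpi(r)$ and $\varpi(\rho)$, and the bound follows. If $r\geq r_*$, then
\[
\rho=r+\zeta\cdot e^{i(\theta+t\Omega(r))}+O(t^{-2}),\qquad \arg x=\theta+t\Omega(r)+O(|t|^{-1}).
\]
By \eqref{ibp}, $t\,\Omega'(r)\zeta=-ia(r)e^{it\Omega(r)}+O(|t|^{-1})$. Therefore, modulo $2\pi$,
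\[
\phi=\theta-t\big(\Omega(\rho)-\Omega(r)\big)+O(|t|^{-1})=\theta+\im\big(\overline{a(r)}e^{i\theta}\big)+O(|t|^{-1}).
\]
By \eqref{vortintro} and \eqref{kepler}, $\omega(x,t)=\omega_\infty\big(r,\theta+\im(\overline{a(r)}e^{i\theta})\big)$. Since $\omega_\infty$ is Lipschitz, \eqref{rate3} follows.
\end{proof}

The scattering profile is the same at $t=-\infty$ and at $t=+\infty$. Theorem \ref{t:rates} covers both small and large data. Indeed, take $a=\kappa a_*$, where $a_*\in C_c^\infty(S)$, $0\le a_*\le1$ and $a_*=1$ on some interval. Then $\omega(0)\to\varpi$ in $C^\infty(\overline\D)$ as $\kappa\to0$, while $\cE(a)\to\infty$ as $\kappa\to1$.

Without regularity of $a$, damping still occurs, but it can be arbitrarily slow.

\begin{proposition}
Let $\varpi$ be nonconstant on $(0,1)$, and let $m(t)>0$ tend to zero as $t\to\infty$. There is $a\in\cB_{1/2}$, vanishing outside $S$, such that
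\[
\limsup_{t\to\infty}\frac{\|u(t)-u_\varpi\|_{L^\infty}}{m(t)}=\infty .
\]
\end{proposition}

\begin{proof}
Let $a_*=\frac12\mathbf 1_S$ and $d_j=\|u[2^{-j}a_*]-u_\varpi\|_{L^\infty}$, which is positive by Lemma \ref{l:enstrophy}. By Lemma \ref{l:RL} and the proof of Lemma \ref{l:weak}, $N(e^{it\Omega}a_*)\to0$ as $|t|\to\infty$. We can therefore choose $t_j\to\infty$ inductively so that
\[
m(t_j)\le\frac{d_j}{2j},\qquad N\big(e^{\pm i(t_j-t_k)\Omega}a_*\big)\le\tfrac12\min(d_j,d_k)\quad\text{for }k<j .
\]
Put $a=\sum_{k\geq1}2^{-k}e^{-it_k\Omega}a_*$. Then $N(e^{it_j\Omega}a-2^{-j}a_*)\le d_j/2$. By Lemma \ref{l:weak}, we conclude that $\|u(t_j)-u_\varpi\|_{L^\infty}\geq d_j/2\geq j\,m(t_j)$.
\end{proof}

\section{Approximation by time-periodic solutions}\label{s:periodic}

We now separate the eccentricity from the shear, by concentrating the first on thin rigid crescents and the second on the annuli between them.

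\begin{proposition}\label{p:periodic}
Let $u$ be the solution with data $(\varpi,a)$, where $a\neq0$ vanishes outside $S$. There are data $(\varpi_n,a_n)$ whose solutions $u_n$ are $2\pi n$-periodic in time, have uniformly bounded vorticity, and satisfy $u_n(t)\to u(t)$ uniformly on $\D$ for every $t$. If $(\varpi,a)$ is smooth, so is $(\varpi_n,a_n)$. If $\Omega=0$ on $[1,\infty)$, the same is true of $\Omega_n$.
\end{proposition}

\begin{proof}
Let $\kappa=\|a\|_{L^\infty}<\kappa'<1$. For $\lambda>0$ small enough, there is a smooth $1$-periodic function $\chi$ with
\[
0\le\chi\le\kappa'/\kappa,\qquad\int_0^1\chi=1,\qquad\chi=0\ \text{ on }[\tfrac12-\lambda,\tfrac12+\lambda].
\]
Choose also a smooth function $h$ with $h(s+1)=h(s)+1$ and $h=0$ on $[-\frac12+\lambda,\frac12-\lambda]$. Then $h$ takes integer values wherever $\chi\ne0$. Define
\[
\Omega_n\equiv\frac1n\,h(n\Omega),\qquad\varpi_n\equiv2\Omega_n+h'(n\Omega)\,\sigma,\qquad a_n\equiv\chi(n\Omega)\,a .
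\]
Since $(r^2\Omega_n)'=r\varpi_n$, the function $\Omega_n$ is the angular velocity of the vortex $\varpi_n$. We have $\|\Omega_n-\Omega\|_{L^\infty}\le C/n$, $\|\varpi_n\|_{L^\infty}\le C$ and $a_n\in\cB_{\kappa'}$. By Lemma \ref{l:gradient}, the fields $u_n(t)$ have a common Lipschitz constant $L'$. Where $a_n\ne0$ we have $n\Omega_n\in\Z$. Hence $b_n(t)\equiv e^{it\Omega_n}a_n$ is $2\pi n$-periodic, and so is $u_n$.

The Fourier series
\[
\chi(n\Omega)-1=\sum_{k\ne0}\hat\chi(k)\,e^{2\pi ikn\Omega}
\]
converges absolutely, so Lemma \ref{l:RL} gives $a_n\wto a$. For fixed $t$ it follows that $b_n(t)\wto b(t)$ and $\Omega_nb_n(t)\wto\Omega b(t)$. The corresponding primitives \eqref{zetav}, which we denote by $\zeta_n,v_n$ and $\zeta,v$, therefore converge uniformly. As in Lemma \ref{l:weak},
\[
\|u_n(t)-u(t)\|_{L^\infty(\D)}\le\|v_n-v\|_{L^\infty}+\|\Omega_n-\Omega\|_{L^\infty}+L'\|\zeta_n-\zeta\|_{L^\infty}\to0 .
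\]
The last two assertions follow from the definitions and from $h(0)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmdomain}]
Choose a smooth $\Omega\not\equiv0$ that is constant near $r=0$ and vanishes for $r\geq1/2$. Let $\varpi=2\Omega+r\Omega'$, and take $0\neq a\in C_c^\infty(S)\cap\cB$. Let $u$ and $u_n$ be as in Proposition \ref{p:periodic}. By \eqref{defu} and \eqref{pressure}, these smooth solutions and their pressures vanish outside $\D$.

Take a closed disc in $M$, with center $x_0$ and radius $\delta$. The rescaled fields
\[
\mu\delta\,u\Big(\frac{x-x_0}\delta,\mu t\Big),\qquad\mu\delta\,u_n\Big(\frac{x-x_0}\delta,\mu t\Big)
\]
solve \eqref{euler} in $M$. For $\mu>0$ small, all their vorticities are bounded by $1$. Statement (1) follows from Theorem \ref{t:main}, and (2) from Proposition \ref{p:periodic}. A weak-$*$ closed set that attracts all orbits in the unit ball contains every periodic orbit in that ball. By (2), it then contains the orbit of $\omega$.
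\end{proof}

\section{End states near the Poiseuille flow}\label{s:poiseuille}

This section proves Theorem \ref{thmpoiseuille}. Here $\T=\R/2\pi\Z$.

\subsection{Construction of the solutions}
Fix $0<r_0<r_1<\dots<r_{2d-1}<1$, and set
\[
A_k\equiv(r_{2k},r_{2k+1})\quad(0\le k\le d-1),\qquad I_j\equiv(r_{2j-1},r_{2j})\quad(1\le j\le d-1).
\]
Choose rationally independent numbers $\nu_1>\dots>\nu_{d-1}>0$. Let $\Omega$ be smooth, with $\Omega'<0$ on each $A_k$ and $\Omega'=0$ elsewhere, with $\Omega=\nu_j$ on $I_j$, and with $\Omega=0$ on $[r_{2d-1},\infty)$. Take $a_0\in C_c^\infty(A_0)$ and $a_j\in C_c^\infty(I_j)$, all bounded by $1/2$ and with nonzero integrals.

Let $w$ and $w^\flat$ be the solutions with profile $\varpi=2\Omega+r\Omega'$ and eccentricities
\[
a=a_0+\sum_{j=1}^{d-1}a_j,\qquad a^\flat=\sum_{j=1}^{d-1}a_j .
\]
They are smooth, and they and their pressures are supported in a fixed compact subset of $\D$. By Lemma \ref{l:weak} and \eqref{ibp},
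\begin{equation}\label{wrate}
\|w(t)-w^\flat(t)\|_{L^\infty}\le N(e^{it\Omega}a_0)=O(|t|^{-1}).
\end{equation}
By Theorem \ref{t:main}(3), the orbit of $\curl w$ is not precompact in $L^2$.

Next we flatten Poiseuille flow near its critical line. Fix $g\in C_c^\infty(-2,2)$ with $g(Y)=1-Y^2$ for $|Y|\le1$ and $\int g=0$. For $0<\delta<1/2$ let
\[
U_\delta(x_2)\equiv x_2^2+\delta^2g(x_2/\delta).
\]
Then $U_\delta=\delta^2$ for $|x_2|\le\delta$, and $\int_{-1}^1U_\delta=2/3$. For $\mu>0$ define
\begin{equation}\label{glue}
u(x,t)\equiv(U_\delta(x_2),0)+\mu\delta\,w\Big(\frac{x_1-\delta^2t}\delta,\frac{x_2}\delta,\mu t\Big),
\end{equation}
where the last term is periodized in $x_1$. Define $u^\flat$ in the same way from $w^\flat$.

In the strip $|x_2|<\delta$, the field \eqref{glue} is a Galilean transform of a solution. Outside the support of its last term, it is a shear flow. It therefore solves \eqref{euler} in the channel, and so does $u^\flat$. The last term is divergence free and supported in a small disc, so it carries no flux.

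Statement (3) of the theorem now follows. The rate is \eqref{wrate}. Horizontal translations form a compact group, so precompactness of the orbit of $\omega$ would imply that of $\curl w$.

\subsection{The limit motion}
For $\varphi=(\varphi_0,\dots,\varphi_{d-1})\in\T^d$, let $b_\varphi=\sum_{j\geq1}e^{i\varphi_j}a_j$ and
\[
V(\varphi)\equiv(U_\delta(x_2),0)+\mu\delta\,u[b_\varphi]\Big(\frac{x_1-\varphi_0}\delta,\frac{x_2}\delta\Big).
\]
This field is smooth in $(\varphi,x)$, and
\[
u^\flat(t)=V(\delta^2t,\mu\nu_1t,\dots,\mu\nu_{d-1}t).
\]
For fixed $\delta$, these $d$ frequencies are rationally independent for all $\mu$ outside a countable set.

We claim that $V$ is injective. The function $\zeta_{b_\varphi}$ takes a constant value $z_k$ on each $A_k$, with
\[
z_{d-1}=0,\qquad z_j-z_{j-1}=e^{i\varphi_j}\int a_j .
\]
By \eqref{Du}, the set of points in the strip $|x_2|<\delta$ where the symmetric gradient of $V(\varphi)$ is nonzero consists of $d$ disjoint open annuli. They have different radii, and their centers are $\varphi_0+\delta z_k$. So $V(\varphi)$ determines these centers, and hence $\varphi$. For $\mu$ as above, the closure of the orbit of $u^\flat$ is therefore the $d$-dimensional torus $V(\T^d)$. If $d=1$, then $u^\flat$ is a non-shear traveling wave of speed $\delta^2$. This proves (2).

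\subsection{Distance to the Poiseuille flow}
By \eqref{glue},
\[
\omega+2x_2=-\delta g'(x_2/\delta)+\mu\,(\curl w)\Big(\frac{x_1-\delta^2t}\delta,\frac{x_2}\delta,\mu t\Big),
\]
and likewise for $\omega^\flat$. By scaling, the first term has $H^s$ norm at most $C\delta^{3/2-s}$. Since $s<3/2$, we can fix $\delta$ so that this is less than $\epsilon/2$. At $t=0$, the second term has $H^s$ norm at most $C_\delta\,\mu$. For $\omega^\flat$ the same bound holds at all times, because $\T^d$ is compact. Taking $\mu$ small and outside the countable exceptional set gives (1), and completes the proof of Theorem \ref{thmpoiseuille}. \qed

\end{document}
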